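\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\roman*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Co}{\mathbb C}
\newcommand{\hh}{\mathfrak h}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\Ht}{\widetilde H}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\di}{\mathrm d}
\newcommand{\eu}{\mathrm e}
\newcommand{\iu}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}

\title{Spectral gap and quantized Hall conductivity\\ of the weakly interacting electron gas in the continuum}
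\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the many-body Schr\"odinger operator of spinless fermions on a two-dimensional torus, with a constant magnetic field, a bounded external potential and a pair interaction. There is no mean-field approximation, no ultraviolet cutoff and no projection onto Landau levels. When the chemical potential lies in a one-body spectral gap, we prove that weak interactions leave the ground state unique and gapped, uniformly in the volume. The pair potential may have a Coulomb singularity and a non-integrable repulsive tail $|z|^{-s}$ with any $s>1$. For the unscreened Coulomb potential on a torus of side $L$, we need a coupling of order at most $1/\log L$.

The density of the ground state is exactly the non-interacting one, and its Kubo conductivity equals the non-interacting quantized value up to an error exponentially small in $L$. This removes the Hartree--Fock approximation from the universality theorem of Cornean, Giacomelli, Monaco and Thorn.
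\end{abstract}

\tableofcontents

\section{Introduction and main results}

Cornean, Giacomelli, Monaco and Thorn \cite[Theorem~1.5]{CGMT} showed that a weakly interacting Fermi gas with $N$ filled Landau levels has density $Nb/2\pi$, provided that the gas is described by a magnetic-translation-invariant solution of the Hartree--Fock equation. Through the St\v reda formula \cite{Streda}, this gives a Hall conductivity $N/2\pi$ independent of the interaction. Here we prove the corresponding statement for the ground state of the many-body Hamiltonian itself. The main task is to show that this Hamiltonian has a spectral gap which does not close as the volume grows.

\paragraph{The many-body Hamiltonian.}
Let $\Lambda=\R^2/L\Z^2$ with $L\ge1$, and let $b\geq0$ satisfy $bL^2=2\pi M$ with $M\in\Z$. The one-particle space $\hh\simeq L^2(\Lambda)$ consists of the locally square-integrable functions on $\R^2$ that are fixed by the magnetic translations $f\mapsto \eu^{\iu b(z_2y_1-z_1y_2)/2}f(z-y)$ with $y=(L,0)$ and $y=(0,L)$. Put
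\[
\Pi=-\iu\nabla-\tfrac b2(-z_2,z_1),\qquad h=\Pi^2+U,
\]
where $U\in L^\infty(\Lambda)$ is real and otherwise arbitrary. For $U=0$ and $b>0$, the eigenvalues of $h$ are the Landau levels $(2j+1)b$, $j\ge0$, each of multiplicity $M$. We fix $B,g>0$ and assume that the chemical potential $\mu$ lies in a gap:
\begin{equation}\label{eq:gap}
\operatorname{dist}(\mu,\sigma(h))\ge g,\qquad b+|\mu|+\|U\|_\infty\le B .
\end{equation}
Let $P=\one_{(-\infty,\mu)}(h)$, $Q=1-P$, $n_0=\tr P$ and $\rho_0(z)=P(z,z)$.

Write $\|f\|_{\mathcal W}=\int_\Lambda\sup_{|z'-z|\le1}|f(z')|\,\di z$. The pair potential is a sum $v=v_0+v_1+u$ of real even functions on $\Lambda$, where $u\in C^1(\Lambda)$ has non-negative Fourier coefficients. The long-range part $u$ is neutralized by a real background potential $W$. We assume that, for some $\nu>0$,
\begin{equation}\label{eq:pot}
\begin{gathered}
|v_0(z)|\le \nu\,|z|^{-1}\one_{|z|\le1},\qquad \|v_1\|_{\mathcal W}\le\nu,\\
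\|u\|_\infty+\|\nabla u\|_{\mathcal W}\le\nu,\qquad \|W-u*\rho_0\|_\infty\le\nu .
\end{gathered}
\end{equation}
The short-range case is $u=W=0$. The Hamiltonian is $H=\bigoplus_{n\ge0}H_n$, where
\begin{equation}\label{eq:H}
H_n=\sum_{i=1}^n\big(h-\mu-2\lambda W\big)_{z_i}+2\lambda\sum_{1\le i<j\le n}v(z_i-z_j)\qquad\text{on }\textstyle\bigwedge^n\hh .
\end{equation}
Each $H_n$ is self-adjoint on the domain of the kinetic energy and has compact resolvent (see Section~\ref{sec:pauli}). For $U=W=0$ this is the Hamiltonian (1.1) of \cite{CGMT}, with a chemical potential added.

\paragraph{Earlier work.}
For lattice fermions with short-range interactions the picture is well developed. Giuliani, Mastropietro and Porta \cite{GMP} proved universality of the Hall conductivity at weak coupling. Hastings \cite{Hastings}, De Roeck and Salmhofer \cite{DRS} and Koma \cite{Koma20} proved stability of the gap. Marcelli, Miyao, Monaco, Teufel and Wesle \cite{MMMTW} recently treated Hofstadter-like models at arbitrary flux. Assuming a many-body gap, the Hall conductance averaged over boundary conditions is a Chern number \cite{NTW,AS}. On the lattice the average can be removed, with errors smaller than any power of $1/L$ \cite{HM,BBDF}; see also \cite{Koma15}, and \cite{KWKH} for numerical evidence of an exponential rate. Stability under summable power-law interactions was proved for a class of spin models by Lapa and Levin \cite{LL}, who raise the non-summable case as a question.

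These methods rely on bounded local interactions or on determinant bounds, which are not available for \eqref{eq:H}. In the continuum, Lieb--Robinson bounds are known for regularized interactions \cite{GNRS} and in one dimension \cite{LLS}; see \cite{DN} for the present state of the magnetic theory. The recent results on the Laughlin gap \cite{OAI} concern a Hamiltonian restricted to the lowest Landau level. We know of no earlier proof of a uniform gap for \eqref{eq:H} at filled Landau levels, even for smooth compactly supported $v$.

\subsection{Main results}

\begin{theorem}\label{thm1}
Let $B,g>0$ and $0<\eta<1$. There exist $\lambda_0,L_0>0$, depending only on these three numbers, with the following property. Assume \eqref{eq:gap}, \eqref{eq:pot}, $L\ge L_0$ and $|\lambda|\,\nu\le\lambda_0$. If $u\neq0$, assume also $\lambda\ge0$. Then:
\begin{enumerate}
\item The bottom $E_0$ of the spectrum of $H$ is a simple eigenvalue, and the rest of the spectrum lies in $[E_0+(1-\eta)g,\infty)$.
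\item The ground state has exactly $n_0$ particles.
\end{enumerate}
\end{theorem}

The gap holds on the whole Fock space, so it covers both neutral and charged excitations. Let $\Psi_0$ be the normalized ground state, let $R_0$ be the reduced resolvent of $H$ at $E_0$, and let $\mathcal J_k=2\sum_i(\Pi_k)_{z_i}$ be the total current. The Kubo formula for the Hall conductivity reads
\begin{equation}\label{eq:kubo}
\sigma_{\rm H}=\frac{2}{L^2}\operatorname{Im}\langle R_0\mathcal J_1\Psi_0,R_0\mathcal J_2\Psi_0\rangle ,
\end{equation}
with scalar products antilinear in the first slot. No average over boundary conditions is taken.

\begin{theorem}\label{thm2}
Under the assumptions of Theorem~\ref{thm1}, the following hold.
\begin{enumerate}
\item There is an integer $\mathcal C$, determined by $h$ and $\mu$ alone, such that
\[
|2\pi\sigma_{\rm H}-\mathcal C|\le C\eu^{-cL},
\]
where $C,c>0$ depend only on $B,g,\eta$.
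\item Suppose that $b>0$, that exactly $N$ Landau levels lie below $\mu$, and that all Landau levels are at distance at least $\|U\|_\infty+g$ from $\mu$. Then $\mathcal C=N$, and the density of the ground state is exactly
\[
\frac{n_0}{L^2}=\frac{Nb}{2\pi}.
\]
\item If, in the situation of {\rm(ii)}, $U=0$ and $W$ is constant, then $\sigma_{\rm H}=N/2\pi$ exactly.
\end{enumerate}
\end{theorem}

Part (ii) is the density formula of \cite{CGMT} for the exact ground state. The constants are locally uniform in $(b,\mu)$, so the St\v reda slope is $N/2\pi$, and part (i) shows that it agrees with the Kubo conductivity.

\begin{remark}[Admissible potentials]\label{rmk:examples}
The periodization of any even function bounded by $C|z|^{-1}(1+|z|)^{-1-\delta}$, $\delta>0$, satisfies \eqref{eq:pot} with $u=W=0$ and with $\nu$ independent of $L$. This covers, for both signs of $\lambda$, the example $\eu^{-\alpha|z|}\ln|z|$ of \cite{CGMT}, the Yukawa potential $\eu^{-\alpha|z|}/|z|$ and the gate-screened Coulomb potential.

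For long-range tails, consider $\int_1^\infty t^{-1-s/2}\eu^{-|z|^2/t}\,\di t$, which behaves like a multiple of $|z|^{-s}$ at infinity. Define $u$ by periodizing each Gaussian and removing its mean. By Poisson summation, each resulting function has non-negative Fourier coefficients, is bounded by a constant, and has a gradient of $\mathcal W$-norm at most $C\sqrt t\,\eu^{-t/L^2}$. Hence
\[
\|u\|_\infty+\|\nabla u\|_{\mathcal W}\le C+C\int_1^\infty t^{-(1+s)/2}\,\eu^{-t/L^2}\,\di t \qquad (s\ge1).
\]
For $s>1$ this is bounded uniformly in $L$. For $s=1$ it is $O(\log L)$, and adding the contribution of $t<1$, which is of the form $v_0+v_1$, gives a multiple of the periodic Coulomb potential.

One may always take $W=u*\rho_0$. If $U=0$ and $b>0$, then $\rho_0$ has period $L/M=2\pi/(bL)$, so a uniform background is also admissible for large $L$.
\end{remark}

\begin{remark}[What is not proved]
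For the unscreened Coulomb potential we only reach $0\le\lambda\le c/\log L$, that is, samples of side up to $\eu^{c/\lambda}$. A threshold independent of $L$ at this endpoint remains open. Also, \cite{CGMT} allows arbitrary integrable local singularities, and we do not. Some restriction is unavoidable here, since such a singularity can make $H_2$ unbounded below. We do not treat positive temperatures or mobility gaps.
\end{remark}

\begin{remark}[Strategy]
In Section~\ref{sec:lattice} we pass to particles and holes and give each excitation a redundant label, indicating a large cell near which it sits. In the enlarged Fock space the Fermi sea is a product state, and the hopping between labels is small. The Pauli principle bounds the interaction in a cell by the kinetic energy there. Both grow like the square of the particle number, which is where the dimension enters. In Section~\ref{sec:fixed} we find the ground state in the form $\eu^T$ by Banach's fixed point theorem.

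The ansatz $\eu^T$ is due, in this context, to Kirkwood and Thomas \cite{KT}. Its use as a fixed-point problem and for gap estimates follows Datta and Kennedy \cite{DK} and Yarotsky \cite{Y04}; see also \cite{BDL}, and \cite{Y06} for relatively bounded perturbations of spin systems. Auxiliary fermions were used to prove gap stability in \cite{Hastings}, and redundant frames are a main tool of \cite{CGMT}. What we add is the embedding of Section~\ref{sec:lattice} with its operator bounds, the treatment of non-summable interactions, and the use of analyticity in the flux in Section~\ref{sec:hall}.
\end{remark}

From now on we rescale $\lambda$ so that $\nu=1$. The constants $C,c>0$ depend only on $B,g,\eta$ and may change from line to line.

\section{Preliminaries: the Fermi projection and the Pauli principle}

\subsection{Locality of the Fermi projection}

The energy of a particle or a hole is
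\[
\omega=|h-\mu|=h-\mu-2F,\qquad F=(h-\mu)P .
\]
By \eqref{eq:gap}, $\omega\ge g$ and $c(\Pi^2+1)\le\omega\le C(\Pi^2+1)$.

\begin{lemma}\label{lem:CT}
Let $D,D'\subset\Lambda$ be measurable sets at distance $d$, and let $\chi\in C^\infty(\Lambda)$. Then
\begin{align*}
\|\one_DP\one_{D'}\|+\|\one_DF\one_{D'}\|&\le C\eu^{-cd},\\
\|\one_DP\one_{D'}\|_{\HS}+\|\one_D\Pi P\one_{D'}\|_{\HS}&\le C|D'|^{1/2}\eu^{-cd},\\
\|[\chi,\omega]\,\omega^{-1/2}\|&\le C(\|\nabla\chi\|_\infty+\|\Delta\chi\|_\infty).
\end{align*}
\end{lemma}

\begin{proof}
We use the Combes--Thomas method \cite{CT}. Both $P$ and $F$ are integrals of bounded multiples of $(h-\zeta)^{-1}$ over a contour of length at most $C$, on which $\|(\Pi^2+1)(h-\zeta)^{-1}\|\le C$. The third bound follows from $[\chi,h]=2\iu\nabla\chi\cdot\Pi+\Delta\chi$ and $[\chi,(h-\zeta)^{-1}]=-(h-\zeta)^{-1}[\chi,h](h-\zeta)^{-1}$.

Let $f$ be a small multiple of the distance from $D'$, mollified on the unit scale. Since $\eu^fh\eu^{-f}=(\Pi+\iu\nabla f)^2+U$, a Neumann series shows that the resolvent bound also holds for this operator. Thus $\eu^fF\eu^{-f}$ and $(\Pi^2+1)P_{\pm f}$ have norm at most $C$, where $P_f=\eu^fP\eu^{-f}$. This gives the first bound.

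The diamagnetic inequality gives $\|(\Pi^2+1)^{-1}\one_{D'}\|_{\HS}\le C|D'|^{1/2}$. Using $P_f=P_f^2$ and $P_f^*=P_{-f}$, we obtain
\[
\|(\Pi^2+1)P_f\one_{D'}\|_{\HS}\le\|(\Pi^2+1)P_f\|\,\|(\Pi^2+1)P_{-f}\|\,\|(\Pi^2+1)^{-1}\one_{D'}\|_{\HS}\le C|D'|^{1/2}.
\]
The second bound follows because $\Pi P=\eu^{-f}(\Pi+\iu\nabla f)P_f\eu^f$.
\end{proof}

\subsection{The Coulomb singularity}\label{sec:pauli}

The functions in the next lemma may take values in a Hilbert space. We write $r_{ij}=|z_i-z_j|$.

\begin{lemma}\label{lem:pauli}
Let $\Psi\in H^1(\R^{2n})$ be antisymmetric in $z_1,\dots,z_n\in\R^2$. Then:
\begin{enumerate}
\item $\|r_{ij}^{-1}\Psi\|^2\le\|\nabla_i\Psi\|^2+\|\nabla_j\Psi\|^2$ for $i\ne j$.
\item $\big\|\sum_{i\ne j}r_{ij}^{-1}\,\Psi\big\|\le Cn\|\nabla\Psi\|$, with a universal constant $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Psi$ is odd in $z_i-z_j$, so its angular mean in this variable vanishes. The Poincar\'e inequality on circles gives (i).

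For (ii), the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\Big(\sum_{i\ne j}\frac1{r_{ij}}\Big)^2\le n\sum_{i\ne j}\frac1{r_{ij}^2}+n\sum_{i,j,k\text{ distinct}}\frac1{r_{ij}r_{jk}} .
\end{equation}
By (i), the first sum has expectation at most $2n\|\nabla\Psi\|^2$. We prove a bound of the same form for the second.

For $D\subset\R^2$, let $n_D=\sum_i\one_D(z_i)$, and let $t_D$ be the quadratic form $\sum_i\|\one_D(z_i)\nabla_i\Psi\|^2$. On a fixed disc or annulus, the Neumann eigenvalues satisfy $\mu_j\ge cj$ for $j=0,1,\dots$. Splitting configuration space according to which particles lie in $D$, we get the local exclusion bound of \cite{DL,LS}:
\begin{equation}\label{eq:excl}
n_D(n_D-1)\le C_D\,t_D,\qquad C_{rD}=r^2C_D .
\end{equation}
Let $A=\{1<|z|\le4\}$ and $A'=\{1/4<|z|<5\}$, and let $r\le1/4$. Suppose that $z_i,z_j\in A$ and $r_{ij}\le r$. For every $w$ with $|w-z_i|<r$, the disc of radius $2r$ about $w$ contains both points and lies in $A'$. Integrating \eqref{eq:excl} over the centres of such discs, we find that the number of these pairs is at most $Cr^2t_{A'}$. For $r>1/4$ it is at most $Ct_A$, again by \eqref{eq:excl}. Integrate against $r^{-2}\di r$ and rescale. For every $m\in\Z$ this gives
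\begin{equation}\label{eq:annulus}
2^{-m}\sum_{i\ne j}\one_{2^mA}(z_i)\one_{2^mA}(z_j)\,r_{ij}^{-1}\le C\,t_{2^mA'} .
\end{equation}

At the cost of a factor $6$, restrict the last sum in \eqref{eq:CS} to $r_{ij}\le r_{jk}\le r_{ik}$. Fix $z_k$ and take it as the origin. Since $r_{ik}\le2r_{jk}$, both $z_i$ and $z_j$ lie in a common annulus $2^mA$, and then $r_{jk}^{-1}\le2^{-m}$. Apply \eqref{eq:annulus} in the remaining $n-1$ variables. The sets $2^mA'$ have bounded overlap, so summing over $m$ and $k$ gives the bound $Cn\|\nabla\Psi\|^2$.
\end{proof}

After localization, (i) shows that the interaction in \eqref{eq:H} is infinitesimally bounded relative to the kinetic energy for each fixed $n$. This justifies the statements made after \eqref{eq:H}. For $a\in\Co^2$ we let $H(\lambda,a)=\bigoplus_n H_n(\lambda,a)$ be the operator obtained by replacing $\Pi$ with $\Pi-a$ in the kinetic energy, keeping $P$ and $W$ fixed. Each $H_n(\lambda,a)$ is an analytic family of type (A).

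\section{Particles and holes on a lattice of cells}\label{sec:lattice}

\subsection{The enlarged Fock space}

Let $\ell\ge2$ be such that $L/\ell$ is an integer, at least $10$. Constants that also depend on $\ell$ are written $C_\ell$; they are bounded for bounded $\ell$. Let $X=(\Z/(L/\ell)\Z)^2$, with the sup-distance. For $x\in X$, let $\Delta_x\subset D_x\subset D'_x$ be the open squares centred at $\ell x$ with sides $\ell$, $2\ell$, $3\ell$. Choose real functions $\chi_x\in C_0^\infty(D_x)$ with
\[
\sum_x\chi_x^2=1,\qquad |\nabla\chi_x|+|\Delta\chi_x|\le C/\ell .
\]
On any one square $D'_x$ we use a gauge in which the vector potential is bounded by $C_\ell$.

Put $\hh_x=L^2(D_x)\subset\hh$. Let $\omega_x$ be the operator on $\hh_x$ defined by restricting the quadratic form of $\omega$ to $H^1_0(D_x)$. Let $\F$ be the fermionic Fock space, with vacuum $\Omega$, over
\[
\mathfrak k=\bigoplus_{x\in X}\big(\hh_x\oplus\overline{\hh_x}\big),
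\]
where the bar denotes complex conjugation. The two summands describe particles and holes with label $x$, and their annihilation operators are $c_x$ and $d_x$. Let $n_x$ be the number of particles plus holes with label $x$, and $q_x$ the number of particles minus holes. Define
\[
G_x=g^{-1}\di\Gamma(\omega_x\oplus\overline{\omega_x}),\qquad G=\sum_xG_x .
\]
We have $\omega_x\ge g$. Comparison with the Dirichlet Laplacian shows that the $j$-th eigenvalue of $\omega_x$ is at least $j/C_\ell$. Hence
\begin{equation}\label{eq:n2}
|q_x|\le n_x\le G_x,\qquad n_x^2\le C_\ell G_x .
\end{equation}

The particle--hole transformation identifies the Fock space over $\hh$ with the Fock space over $Q\hh\oplus\overline{P\hh}$. It sends $\di\Gamma(h-\mu)$ to $\di\Gamma(\omega\oplus\overline\omega)+\tr F$. Compose it with the second quantization of the isometry
\[
J\colon Q\hh\oplus\overline{P\hh}\to\mathfrak k,\qquad J(f\oplus f')=(\chi_xf\oplus\chi_xf')_{x\in X}.
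\]
The result is an isometry $\iota$ from the physical Fock space into $\F$. It sends the Fermi sea to $\Omega$, and it intertwines the physical annihilation operators and their adjoints with
\begin{equation}\label{eq:psi}
\psi(f)=\sum_x\big(c_x(\chi_xQf)+d_x^*(\chi_x\overline{Pf})\big)
\end{equation}
and $\psi(f)^*$.

A \emph{sector} is a joint eigenspace of all the $n_x$ and $q_x$. Its \emph{support} is the set $\{x:n_x\neq0\}$. Writing $\phi=\sum_{\mathbf n}\phi_{\mathbf n}$ for the decomposition into sectors, we put
\[
\|\phi\|_1=\sum_{\mathbf n}\|\phi_{\mathbf n}\|,\qquad \B=\{\phi:\|\phi\|_1<\infty\},\qquad \B^1=\{\phi\in\B\cap D(G):G\phi\in\B\}.
\]
The space $\B^1$ carries the graph norm. A physical state has at most $n_0$ holes, and $J$ is bounded for the graph norms of $\omega$ and the $\omega_x$. Therefore $\iota D(H_n)\subset\B^1$ for every $n$. For $S\subset X$ and a non-zero $\phi\in D(G)$ in a single sector, let
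\[
e_S(\phi)=1+\sum_{x\in S}\langle\phi,G_x\phi\rangle/\|\phi\|^2 .
\]

The non-summable part of the interaction will be
\[
\K=\sum_{x,y}K_{xy}q_xq_y=\sum_xq_xY_x,\qquad K_{xy}=g^{-1}\lambda\,u(\ell x-\ell y),\qquad Y_x=\sum_yK_{xy}q_y .
\]
Our sign assumptions give $\K\ge0$. By \eqref{eq:pot}, the discrete gradient $\kappa(x)=\max_{|e|\le1}|K_{x+e,0}-K_{x,0}|$ satisfies $\sum_x\kappa(x)\le C_\ell|\lambda|$. We take $|\lambda|$ so small that
\begin{equation}\label{eq:kappa}
\textstyle\sum_x\kappa(x)\le1 .
\end{equation}

\subsection{Small perturbations}

An operator is \emph{localized in $S\subset X$} if it is even and acts only on the tensor factor of $\F$ belonging to the labels in $S$.

\begin{definition}\label{def:size}
An operator $V\colon\B^1\to\B$ has \emph{size at most $\eps$} if it is a finite sum of terms $V_\alpha$, each localized in a set $S_\alpha$ of at most $54$ sites, with the following properties. There are numbers $\eps_\alpha$ such that
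\begin{equation}\label{eq:size1}
\|V_\alpha\phi\|_1\le\eps_\alpha\,e_{S_\alpha}(\phi)\,\|\phi\|\qquad\text{for all non-zero $\phi\in D(G)$ in a single sector}.
\end{equation}
Moreover, for every $x\in X$,
\begin{equation}\label{eq:size2}
\sum_{\alpha:\,x\in S_\alpha}\eps_\alpha\le\eps,\qquad\sum_\alpha\kappa_{x,\alpha}\,\eps_\alpha\le\eps ,
\end{equation}
where $\kappa_{x,\alpha}$ bounds the change of $Y_x$ between any two sectors connected by $V_\alpha$.
\end{definition}

We verify \eqref{eq:size2} with the following criterion.

\begin{lemma}\label{lem:sum}
Suppose that each term $V_\alpha$ has two centres $y,y'\in X$, possibly equal, and an integer radius $d\ge0$, with at most $C(1+d)^8$ terms for each triple $(y,y',d)$. Suppose that $S_\alpha$ has at most $54$ sites and lies in the union of the balls of radius $d+2$ about $y$ and $y'$. Suppose also that $V_\alpha$ changes the charges $(q_x)$ only by moving at most one unit inside each of the two balls. If \eqref{eq:size1} holds with $\eps_\alpha=m(y,y')\eu^{-cd}$, and all row and column sums of $m$ are at most $m_0$, then $V$ has size at most $Cm_0$.
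\end{lemma}

\begin{proof}
The first sum in \eqref{eq:size2} is at most $Cm_0\sum_d(1+d)^{10}\eu^{-cd}$. For the second, move each charge along a path inside its ball. This shows that we can take
\[
\kappa_{x,\alpha}=\sum_{|w-y|\le d+2}\kappa(x-w)+\sum_{|w-y'|\le d+2}\kappa(x-w).
\]
Sum the first part over $y'$ and then $y$, and the second in the opposite order. By \eqref{eq:kappa} we obtain the same bound.
\end{proof}

\subsection{The Hamiltonian in the enlarged space}

\begin{proposition}\label{prop:embed}
For every $\eps>0$ there exist $\lambda_0,a_0,L_0>0$, depending only on $\eps,B,g$, such that the following holds. Let $L\ge L_0$ and $|\lambda|\le\lambda_0$, with $\lambda\ge0$ if $u\ne0$. For a suitable $\ell$ there are operators
\[
\Ht(s,a)=G+s\K+V(s,a),\qquad s\in[0,1],\quad a\in\Co^2,\quad|a_1|,|a_2|\le a_0,
\]
such that $V(s,a)$ is polynomial in $(s,a)$ and has size at most $\eps$, $\Ht(0,0)\Omega=0$, and
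\begin{equation}\label{eq:intertwine}
\Ht(s,a)\,\iota=g^{-1}\iota\,\big(H(s\lambda,a)-e(s)\big)\qquad\text{on each }D(H_n).
\end{equation}
Here $e(s)$ is a real affine function with $e(0)=\tr F$.
\end{proposition}

\begin{proof}
We say that an operator $\widetilde O$ on $\F$ \emph{represents} a physical operator $O$ if $\widetilde O\iota=\iota O$. We represent the parts of $H$ one at a time. Every term below maps a sector into a bounded number of sectors, so it suffices to prove \eqref{eq:size1} with the Hilbert norm on the left. Throughout, $\phi$ is a unit vector in one sector, $S$ is the set in which the term is localized, $e_S=e_S(\phi)$, and $n=4+\sum_{x\in S}n_x$. By \eqref{eq:n2},
\begin{equation}\label{eq:ne}
n\le Ce_S,\qquad n^2\le C_\ell\,e_S .
\end{equation}

\medskip
\noindent{\bf Step 1: the free Hamiltonian.}
Let $t_{xy}=\one_{D_x}[\chi_x,\omega]\chi_y$, viewed as a map from $\hh_y$ to $\hh_x$. For $f\in D(h)$ we have $\omega_x\chi_xf=\one_{D_x}\omega\chi_xf$, and hence
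\[
\omega_x\chi_xf+\sum_yt_{xy}\chi_yf=\chi_x\omega f .
\]
Consequently $\di\Gamma(h-\mu)-\tr F$ is represented by $gG+\sum_{x,y}\di\Gamma(t_{xy}\oplus\overline{t_{xy}})$, which annihilates $\Omega$.

Lemma~\ref{lem:CT} gives
\[
\|t_{xy}\omega_y^{-1/2}\|\le C\ell^{-1}\eu^{-c|x-y|}.
\]
Indeed, for $|x-y|\le2$ we use its third bound. For $|x-y|\ge3$ we have $t_{xy}=-2\chi_xF\chi_y$, whose norm is at most $C\eu^{-c\ell(|x-y|-2)}$. It follows that
\[
\|\di\Gamma(t_{xy}\oplus\overline{t_{xy}})\phi\|\le C\sqrt n\,\|t_{xy}\omega_y^{-1/2}\|\,\|G_y^{1/2}\phi\|\le C\ell^{-1}\eu^{-c|x-y|}e_S .
\]
By Lemma~\ref{lem:sum}, the hopping has size at most $C/\ell$, with $C$ independent of $\ell$.

\medskip
\noindent{\bf Step 2: one-body terms and bounded pair potentials.}
Insert $Q=1-P$ in \eqref{eq:psi}. The field becomes $\psi(z)=\sum_{j\in\{\circ\}\cup X}\psi_j(z)$, where
\[
\psi_\circ(z)=\sum_x\chi_x(z)c_x(z),\qquad
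\psi_x(z)=-c_x\big(\chi_xP(\cdot,z)\big)+d_x^*\big(\chi_x\overline{P(\cdot,z)}\big).
\]
All these operators anticommute, and each lowers the charge by one unit. For $z\in D'_y$, the field $\psi_\circ(z)$ involves only the $25$ sites with $|x-y|\le2$. We include them in $S$. Put $\gamma_\circ=\sqrt n$ and $\gamma_x=\eu^{-c|x-y|}$. The lower bound on $\omega_x$ and Lemma~\ref{lem:CT} give
\begin{equation}\label{eq:fields}
\int_{D'_y}\|\nabla\psi_\circ(z)\phi\|^2\di z\le C_\ell e_S,\qquad
\int_{D'_y}\big(\|\psi_x(z)\|^2+\|\nabla\psi_x(z)\|^2\big)\di z\le C_\ell\gamma_x^2 .
\end{equation}
On vectors with at most $n$ excitations in $S$, the map $\psi_j\colon\F\to L^2(D'_y;\F)$ has norm at most $C_\ell\gamma_j$. The same bound holds for its adjoint $\Theta\mapsto\int\psi_j^*(z)\Theta(z)\di z$.

A one-body potential $f$ is represented by the sum over $y,i,j$ of $\int_{\Delta_y}f\,\psi_i^*\psi_j$. The operator $\di\Gamma(\Pi_k)$ is represented by the sum of $\int_{\Delta_y}\psi_i^*\,\Pi_k\psi_j$. Applied to $\phi$, these terms have norm at most
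\[
C_\ell\|f\|_\infty\gamma_i\gamma_j\qquad\text{and}\qquad C_\ell\gamma_i\gamma_j(e_S/n)^{1/2},
\]
respectively. A pair potential $\sum_{i\neq j}w(z_i,z_j)$ is represented by the sum of the terms
\begin{equation}\label{eq:quartic}
\int_{\Delta_y}\int_{\Delta_{y'}}w(z,z')\,\psi_i^*(z)\psi_{i'}^*(z')\psi_{j'}(z')\psi_j(z)\,\di z'\,\di z .
\end{equation}
Applied to $\phi$, such a term has norm at most $C_\ell\gamma_i\gamma_j\gamma_{i'}\gamma_{j'}\sup_{\Delta_y\times\Delta_{y'}}|w|$, where the primed weights refer to the centre $y'$.

In each case, let $d$ be the largest distance from a label in $X$ to its centre, with $d=0$ if all labels are $\circ$. The product of the weights is at most $n^2\eu^{-cd}$ for \eqref{eq:quartic}, and at most $n\eu^{-cd}$ for the one-body terms. So \eqref{eq:ne} and Lemma~\ref{lem:sum} apply. The three representatives have size at most $C_\ell\|f\|_\infty$, $C_\ell$, and, for symmetric $w$,
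\begin{equation}\label{eq:wnorm}
C_\ell\sup_y\sum_{y'}\ \sup_{\Delta_y\times\Delta_{y'}}|w| .
\end{equation}
This takes care of $v_1$ and of the terms containing $a$.

\medskip
\noindent{\bf Step 3: the singularity.}
Write $v_0(z-z')=\sum_yw_y(z,z')$, where
\[
w_y(z,z')=\tfrac12v_0(z-z')\big(\one_{\Delta_y}(z)+\one_{\Delta_y}(z')\big)
\]
vanishes outside $D_y\times D_y$. Fix $\theta\in C_0^\infty(D'_y)$ with $0\le\theta\le1$ and $\theta=1$ on $D_y$. Expand the fields as before and symmetrize in the two annihilation labels. The resulting terms act on $\phi$ as
\begin{equation}\label{eq:sing}
\begin{gathered}
\iint w_y(z,z')\,\psi_i^*(z)\psi_{i'}^*(z')\,\Theta_{jj'}(z,z')\,\di z\,\di z',\\
\Theta_{jj'}(z,z')=\tfrac12\big(\psi_{j'}(z')\psi_j(z)+\psi_j(z')\psi_{j'}(z)\big)\phi .
\end{gathered}
\end{equation}
The function $\Theta_{jj'}$ is antisymmetric in $z,z'$. Apply Lemma~\ref{lem:pauli}(i) to $\theta(z)\theta(z')\Theta_{jj'}$. When a derivative falls on $\psi_\circ$, anticommute so that this factor acts first on $\phi$. Then \eqref{eq:fields} gives
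\[
\|w_y\Theta_{jj'}\|_{L^2}\le C_\ell\gamma_j\gamma_{j'}(e_S/n)^{1/2}.
\]
If at least one of the four labels differs from $\circ$, the norm of \eqref{eq:sing} is therefore at most
\[
C_\ell\,n^{3/2}\eu^{-cd}(e_S/n)^{1/2}\le C_\ell\,\eu^{-cd}e_S .
\]

If all four labels are $\circ$, we use localization in Fock space, as in \cite{DG}. Define a contraction $R\colon\mathfrak k\to L^2(\R^2)$ by $Rf=\theta\sum_x\chi_xf_x$, where the $f_x$ are the particle components of $f$. Then $Zf=Rf\oplus(1-R^*R)^{1/2}f$ is an isometry, and $\Gamma(Z)$ maps $\F$ isometrically into $\F(L^2(\R^2))\otimes\F$. It intertwines $\theta(z)\psi_\circ(z)$ with the annihilation field of the first factor.

For $f\in L^2(D_y)$ we have $ZR^*f=f\oplus0$, so the creation fields are also intertwined on $D_y$. Our term is thus carried to multiplication by $\sum_{i\ne j}w_y(z_i,z_j)$ in the first factor. In that factor, $\Gamma(Z)\phi$ has at most $n$ particles, and its kinetic energy is $\int\|\nabla(\theta\psi_\circ)(z)\phi\|^2\di z\le C_\ell e_S$. Lemma~\ref{lem:pauli}(ii) bounds the norm of the term by $C_\ell\,n\,e_S^{1/2}\le C_\ell e_S$. By Lemma~\ref{lem:sum}, $v_0$ is represented by an operator of size at most $C_\ell$.

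\medskip
\noindent{\bf Step 4: the long-range part.}
Let $N_y$ be the number of electrons in $\Delta_y$, and put $\delta N_y=N_y-\int_{\Delta_y}\rho_0$. Note that $\int_{\Delta_y}\rho_0\le C_\ell$ by Lemma~\ref{lem:CT}. On $\Delta_y\times\Delta_{y'}$, set $w(z,z')=u(z-z')-u(\ell y-\ell y')$. Up to an additive constant,
\[
\lambda\sum_{i\ne j}u(z_i-z_j)-2\lambda\sum_iW(z_i)
=g\sum_{y,y'}K_{yy'}\,\delta N_y\,\delta N_{y'}+\lambda\sum_{i\ne j}w(z_i,z_j)+\lambda\sum_if(z_i),
\]
where
\[
f(z)=2(u*\rho_0-W)(z)-2\int_\Lambda w(z,z')\rho_0(z')\,\di z'-u(0).
\]
By \eqref{eq:pot}, both \eqref{eq:wnorm} and $\|f\|_\infty$ are at most $C_\ell$. Step~2 therefore covers the last two sums.

Normal ordering in \eqref{eq:psi} shows that $\delta N_y$ is represented by $\sum_{x,x'}\rho_y^{xx'}$, where
\[
\rho_y^{xx'}=\di\Gamma\Big(\chi_xQ\one_{\Delta_y}Q\chi_{x'}\oplus\big(-\overline{\chi_xP\one_{\Delta_y}P\chi_{x'}}\big)\Big)+\tau_y^{xx'}+(\tau_y^{xx'})^* .
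\]
The first operator changes the label $x'$ into $x$. The operator $\tau_y^{xx'}$ creates a particle with label $x$ and a hole with label $x'$, with kernel $\chi_xQ\one_{\Delta_y}P\chi_{x'}$. Use Lemma~\ref{lem:CT}, with the operator norm for the first part and the Hilbert--Schmidt norm for the pair terms. On vectors with at most $n$ excitations in $S$, it gives
\begin{equation}\label{eq:rho}
\|\rho_y^{xx'}\|\le C_\ell\,n\,\eu^{-c|x-y|-c|x'-y|}.
\end{equation}

When we sum over $y$, the pair terms cancel because $QP=0$. Moreover, $\sum_{x'}\chi_xQ\chi_{x'}^2f=\chi_xf$ for $f\in Q\hh$, and the same holds with $P$ in place of $Q$. Hence
\[
\sum_{y,x'}\rho_y^{xx'}\iota=q_x\iota .
\]
For any numbers $\beta_y$, the operator $\sum_y\beta_y\,\delta N_y$ is therefore also represented by
\[
\sum_y\beta_yq_y+\sum_{y,x,x'}(\beta_y-\beta_x)\rho_y^{xx'} .
\]
A product of representatives represents the product. Thus $\sum K_{yy'}\delta N_y\delta N_{y'}$ is represented by
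\begin{multline*}
\K+\sum_{y,y',x,x'}(K_{yy'}-K_{xy'})\big(\rho_y^{xx'}q_{y'}+q_{y'}\rho_y^{xx'}\big)\\
+\sum_{y,y',x,x',\xi,\xi'}(K_{yy'}-K_{xy'}-K_{y\xi}+K_{x\xi})\,\rho_y^{xx'}\rho_{y'}^{\xi\xi'} .
\end{multline*}
Let $d$ be the largest of the distances from $x,x'$ to $y$ and from $\xi,\xi'$ to $y'$. Each coefficient is at most $2\sum_{|e|\le2d}\kappa(y-y'+e)$ in absolute value. By \eqref{eq:rho} and \eqref{eq:ne}, each term satisfies \eqref{eq:size1} with
\[
\eps_\alpha=C_\ell\,\eu^{-cd/2}\sum_{e\in X}\eu^{-c|e|/4}\kappa(y-y'+e).
\]
By Lemma~\ref{lem:sum}, the two sums have size at most $C_\ell\sum_x\kappa(x)\le C_\ell|\lambda|$.

\medskip
\noindent{\bf Step 5: choice of the constants.}
Multiply the interaction terms by $s$ and collect everything. We obtain \eqref{eq:intertwine}, with $V(s,a)$ of size at most $C/\ell+C_\ell(|\lambda|+|a|+|a|^2)$. Fix $\ell_0\ge2$ with $C/\ell_0\le\eps/2$. For $L\ge20\ell_0$ there is an admissible $\ell\in[\ell_0,2\ell_0]$. Finally, choose $\lambda_0$ and $a_0$ so small that \eqref{eq:kappa} holds and the second term is at most $\eps/2$.
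\end{proof}

The operator $\Ht$ need not be symmetric, and the next section does not require it.

\section{The fixed point}\label{sec:fixed}

Set
\[
r=\frac{\eta}{8\cdot54},\qquad\eps=\frac r4,
\]
and let $\Ht=\Ht(s,a)=G+s\K+V$ be given by Proposition~\ref{prop:embed} for this $\eps$. By \eqref{eq:n2}, $\Ht$ is bounded from $\B^1$ to $\B$. Let $p_x$ be the projection onto $n_x\ne0$, and let $p$ be the projection onto $\Omega^\perp$.

\subsection{The algebra of excitations}

For vectors $\phi,\phi'$ in single sectors, define $\phi\phi'$ to be their exterior product if their supports are disjoint, and zero otherwise. In the first case,
\[
\|\phi\phi'\|=\|\phi\|\|\phi'\|,\qquad e_S(\phi\phi')\le e_S(\phi)e_S(\phi').
\]
The following facts are checked sector by sector.
\begin{itemize}
\item $\B$ is a Banach algebra with unit $\Omega$, in which even elements are central. The ideal $p\B$ is nilpotent, so $\eu^T$ is a polynomial in $T\in p\B$.
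\item $G_x$, $q_x$, $Y_x$ and $p_x$ are derivations. In particular, $\B^1$ is also a Banach algebra.
\item An operator localized in $S$ commutes with multiplication by any vector whose support is disjoint from $S$.
\end{itemize}

We look for an eigenvector $\eu^T$ with $T$ in the set
\[
\mathcal S=\big\{T\in p\B^1\text{ even}:\ \|Gp_xT\|_1\le r\ \text{ and }\ \|GY_xT\|_1\le r\ \text{ for all }x\in X\big\}.
\]
This set is convex. By Fatou's lemma it is closed for the norm $\|G\cdot\|_1$, and its elements satisfy $\|T\|_1\le\|GT\|_1\le r|X|$. Define
\[
\mathcal N(T)=\eu^{-T}\Ht\eu^T,\qquad
\mathcal L_T\phi=\eu^{-T}\big(\Ht(\phi\,\eu^T)-\phi\,\Ht\eu^T\big).
\]
Here $\Ht\eu^T$ means the operator $\Ht$ applied to the vector $\eu^T$. On even vectors, $\mathcal L_T$ is the derivative of $\mathcal N$ at $T$. We write
\[
G_s=G+s\K,\qquad \mathcal L_T=G_s+\mathcal R_T .
\]
On each sector other than the vacuum, $G\ge1$ and $\K$ is a non-negative scalar. Hence, as operators on $p\B$,
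\begin{equation}\label{eq:res}
\|GG_s^{-1}\|\le1,\qquad\|G(G_s-\zeta)^{-1}\|\le\eta^{-1}\quad\text{if }\operatorname{Re}\zeta\le1-\eta .
\end{equation}

\begin{lemma}\label{lem:linear}
Let $T\in\mathcal S$.
\begin{enumerate}
\item $\|\mathcal R_T\phi\|_1\le\frac\eta2\|G\phi\|_1$ for all $\phi\in\B^1$.
\item $\|\eu^{-T}[D,V]\eu^T\|_1\le r/2$ for $D=p_x$ and for $D=Y_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Summing over the non-zero components of $\phi$, put
\[
|\phi|_S=\sum_{\mathbf n}e_S(\phi_{\mathbf n})\|\phi_{\mathbf n}\|,\qquad
m_x(\phi)=\sum_{\mathbf n}\frac{\langle\phi_{\mathbf n},G_x\phi_{\mathbf n}\rangle}{\|\phi_{\mathbf n}\|}.
\]
The functional $|\cdot|_S$ is a submultiplicative norm which dominates $\|\cdot\|_1$. Indeed, on one sector $\|\phi\|+\|A\phi\|^2/\|\phi\|$ is convex and homogeneous in $\phi$, for $A=(\sum_{x\in S}G_x)^{1/2}$. Condition \eqref{eq:size1} gives $\|V_\alpha\phi\|_1\le\eps_\alpha|\phi|_{S_\alpha}$.

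Let $\phi_S$ be the sum of the components of $\phi$ whose support meets $S$. On these components $\sum_{x\in S}G_x\ge1$, so
\begin{equation}\label{eq:mx}
|\phi_S|_S\le2\sum_{x\in S}m_x(\phi),\qquad m_x(\phi)\le\|Gp_x\phi\|_1,\qquad\sum_xm_x(\phi)\le\|G\phi\|_1 .
\end{equation}
For $S=S_\alpha$ we get $|T_S|_S\le2\cdot54\,r\le1/4$, and therefore $|\eu^{T_S}|_S\,|\eu^{-T_S}|_S\le2$.

Multiplication by $T-T_S$ and by $\phi-\phi_S$ commutes with $V_\alpha$. In the contribution of $V_\alpha$ to $\mathcal L_T\phi$ we may thus replace $T$ by $T_S$ and $\phi$ by $\phi_S$. This contribution has $\|\cdot\|_1$-norm at most
\[
4\eps_\alpha|\phi_S|_S\le8\eps_\alpha\sum_{x\in S_\alpha}m_x(\phi).
\]
By \eqref{eq:size2} and \eqref{eq:mx}, the sum over $\alpha$ is at most $8\eps\|G\phi\|_1=2r\|G\phi\|_1$.

Since $G$ is a derivation, it contributes $G\phi$ to $\mathcal L_T\phi$. Since the $q_x$ are derivations, $\K$ contributes
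\[
\K\phi+2\sum_x(q_x\phi)(Y_xT).
\]
Now $\|Y_xT\|_1\le r$, and $\sum_x\|q_x\phi\|_1\le\|G\phi\|_1$ by \eqref{eq:n2}. Altogether $\|\mathcal R_T\phi\|_1\le4r\|G\phi\|_1$, which proves (i).

For (ii), note that $[D,V_\alpha]$ is localized in $S_\alpha$. It satisfies \eqref{eq:size1} with the constant $\eps_\alpha\one_{x\in S_\alpha}$ if $D=p_x$, and with $\kappa_{x,\alpha}\eps_\alpha$ if $D=Y_x$. Replacing $T$ by $T_{S_\alpha}$ as above and using \eqref{eq:size2}, we obtain the bound $2\eps=r/2$.
\end{proof}

\subsection{Existence of the fixed point}

\begin{proposition}\label{prop:fixed}
There exist $T=T(s,a)\in\mathcal S$ and $E=E(s,a)\in\Co$ with $\Ht\eu^T=E\eu^T$ and the following properties.
\begin{enumerate}
\item $T$ and $E$ are continuous in $(s,a)$ and holomorphic in $a$, and both vanish at $(0,0)$.
\item If $0\ne\Psi\in\B^1$ and $\Ht\Psi=(E+\zeta)\Psi$ with $\operatorname{Re}\zeta\le1-\eta$, then $\zeta=0$ and $\Psi$ is a multiple of $\eu^T$.
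\item There is a linear functional $\mathcal E$ on $\B$, of norm one and holomorphic in $a$, such that $\mathcal E(\Omega)=1$ and $\mathcal E\big(\eu^{-T}(\Ht-E)\Psi\big)=0$ for all $\Psi\in\B^1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the map
\[
\Phi(T)=T-G_s^{-1}p\,\mathcal N(T).
\]
It preserves the even part of $p\B^1$, and its derivative is $-G_s^{-1}p\mathcal R_T$. By \eqref{eq:res}, Lemma~\ref{lem:linear}(i) and convexity, it has Lipschitz constant at most $1/2$ on $\mathcal S$ for the norm $\|G\cdot\|_1$.

We show that $\Phi(\mathcal S)\subset\mathcal S$. Let $T\in\mathcal S$, and let $D$ be $p_x$ or $Y_x$. Then $D$ is a derivation that commutes with $G_s$, and $D\eu^T=(DT)\eu^T\in\B^1$. Sector by sector we have $D\Ht\eu^T=\Ht D\eu^T+[D,V]\eu^T$, and the right side belongs to $\B$. Therefore
\[
D\mathcal N(T)=\mathcal L_T(DT)+\eu^{-T}[D,V]\eu^T,
\]
and so
\[
D\Phi(T)=-G_s^{-1}p\big(\mathcal R_T(DT)+\eu^{-T}[D,V]\eu^T\big).
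\]
Lemma~\ref{lem:linear} gives $\|GD\Phi(T)\|_1\le r/2+r/2=r$, as required.

Banach's theorem now provides a fixed point $T\in\mathcal S$. It satisfies $p\mathcal N(T)=0$, that is, $\Ht\eu^T=E\eu^T$ with $E=\langle\Omega,\mathcal N(T)\rangle$.

(i) The iterates of $\Phi$ starting from $0$ are continuous in $(s,a)$ and holomorphic in $a$, and they converge uniformly. At $(0,0)$ they all vanish, because $\Ht(0,0)\Omega=0$.

(ii) At the fixed point, $\mathcal L_T\phi=\eu^{-T}(\Ht-E)(\phi\,\eu^T)$ and $\mathcal L_T\Omega=0$. Thus $\phi=\eu^{-T}\Psi$ satisfies $\mathcal L_T\phi=\zeta\phi$, and hence $(G_s-\zeta)p\phi=-p\mathcal R_Tp\phi$. By \eqref{eq:res} and Lemma~\ref{lem:linear}(i), $\|Gp\phi\|_1\le\frac12\|Gp\phi\|_1$. So $\phi$ is a multiple of $\Omega$, and then $\zeta=0$.

(iii) By a Neumann series, $p\mathcal L_T\colon p\B^1\to p\B$ is invertible and $\|G(p\mathcal L_T)^{-1}\|\le2$. Put
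\[
\mathcal E(f)=\big\langle\Omega,\ f-\mathcal R_T(p\mathcal L_T)^{-1}pf\big\rangle .
\]
Then $|\mathcal E(f)|\le|\langle\Omega,f\rangle|+\|pf\|_1=\|f\|_1$ and $\mathcal E(\Omega)=1$. Since $\langle\Omega,G_s\phi\rangle=0$, the functional $\mathcal E$ vanishes on the range of $\mathcal L_T$. It is holomorphic in $a$ by (i).
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}\label{sec:proof1}

\begin{proof}
We prove the theorem for $H(\lambda,a)$, for every real $a$ with $|a_1|,|a_2|\le a_0$. For $s\in[0,1]$, let $E_*(s)$ be the lowest eigenvalue of $g^{-1}(H_{n_0}(s\lambda,sa)-e(s))$. It is continuous in $s$, and $E_*(0)=0$. By \eqref{eq:intertwine}, $\iota$ maps a corresponding eigenvector to an eigenvector of $\Ht(s,sa)$ in $\B^1$.

By Proposition~\ref{prop:fixed}, the function $E_*(s)-E(s,sa)$ is continuous and vanishes at $s=0$. At each $s$ it either vanishes or has real part greater than $1-\eta$. Hence it vanishes identically. In particular, $\eu^{T(1,a)}$ is the image under $\iota$ of a ground state of $H_{n_0}(\lambda,a)$.

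Now take any eigenvector of any $H_n(\lambda,a)$, and apply Proposition~\ref{prop:fixed}(ii) to its image under $\iota$. Either it is a multiple of this ground state, or its eigenvalue is higher by more than $(1-\eta)g$. Every $H_n(\lambda,a)$ is self-adjoint with compact resolvent, so both assertions follow.
\end{proof}

\section{Quantization of the Hall conductivity}\label{sec:hall}

Increase $L_0$ so that $2\pi/L<a_0/4$. For $k\in(2\pi/L)\Z^2$, the unitary $\exp(\iu k\cdot\sum_iz_i)$ conjugates $H(\lambda,a)$ into $H(\lambda,a+k)$. By Section~\ref{sec:proof1}, $H(\lambda,a)$ therefore has a unique ground state, with $n_0$ particles, for every $a\in\R^2$. Let $\mathbb P(a)$ be the projection onto it, and put
\[
\sigma(a)=-\iu L^{-2}\tr\big(\mathbb P\,[\partial_{a_1}\mathbb P,\partial_{a_2}\mathbb P]\big).
\]
First-order perturbation theory gives $\sigma(0)=\sigma_{\rm H}$. The function $\sigma$ has period $2\pi/L$ in each variable.

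The unitaries above commute and do not depend on $a$. So the ranges of $\mathbb P(a)$ define a line bundle with connection over $\R^2/(2\pi/L)\Z^2$. As in \cite{NTW,AS}, the mean of $2\pi\sigma$ is its Chern number, in the sign convention
\begin{equation}\label{eq:chern}
\mathcal C=\frac1{2\pi\iu}\int_{[0,2\pi/L]^2}\tr\big(\mathbb P\,[\partial_{a_1}\mathbb P,\partial_{a_2}\mathbb P]\big)\,\di a\ \in\Z .
\end{equation}
This integer is continuous in $\lambda$, so it equals its value at $\lambda=0$. It remains to compare $\sigma(0)$ with the mean of $\sigma$.

\begin{proposition}\label{prop:strip}
The function $\sigma$ extends holomorphically to $|\operatorname{Im}a_1|,|\operatorname{Im}a_2|<a_0/4$, where it is bounded by a constant independent of $L$.
\end{proposition}

\begin{proof}
Use Proposition~\ref{prop:fixed} with $s=1$, and set $\mathcal A_k(a)=\mathcal E(\partial_{a_k}T)$. These functions are holomorphic for $|a_1|,|a_2|<a_0$. Since $\|T\|_1\le|X|\le L^2$, two applications of Cauchy's estimate give
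\begin{equation}\label{eq:curl}
|\partial_{a_1}\mathcal A_2-\partial_{a_2}\mathcal A_1|\le CL^2\qquad\text{for }|a_1|,|a_2|\le a_0/2 .
\end{equation}

For real $a$, the vectors $\Psi(a)=\iota^{-1}\eu^{T}$ form a smooth family of unnormalized ground states, with energy $E_0(a)$. Because the ground state is simple and isolated, there is $\Psi'\in D(H_{n_0})$ such that
\[
\partial_{a_k}\Psi=\frac{\langle\Psi,\partial_{a_k}\Psi\rangle}{\|\Psi\|^2}\,\Psi+\big(H(\lambda,a)-E_0(a)\big)\Psi' .
\]
Apply $\iota$, multiply by $\eu^{-T}$ and apply $\mathcal E$. By \eqref{eq:intertwine} and Proposition~\ref{prop:fixed}(iii), the last term drops out, and we obtain
\[
\mathcal A_k=\langle\Psi,\partial_{a_k}\Psi\rangle/\|\Psi\|^2 .
\]
This is the Berry connection up to a gradient. Hence $\sigma=-\iu L^{-2}(\partial_{a_1}\mathcal A_2-\partial_{a_2}\mathcal A_1)$ for real $a$ in the polydisc.

By \eqref{eq:curl}, $\sigma$ extends to a holomorphic function bounded by $C$ on the box where all real and imaginary parts are less than $a_0/4$ in modulus. This box is wider than a period. Periodicity and the identity theorem then give the extension to the whole strip.
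\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}

\begin{proof}
(i) Expand $\sigma(a)=\sum_{m\in\Z^2}\widehat\sigma_m\eu^{\iu Lm\cdot a}$. Shifting the contours and using Proposition~\ref{prop:strip}, we get
\[
|\widehat\sigma_m|\le C\eu^{-a_0L(|m_1|+|m_2|)/4}.
\]
By \eqref{eq:chern}, $2\pi\widehat\sigma_0=\mathcal C$. Summing over $m\ne0$ at $a=0$ proves the claim.

(iii) We use the argument behind Kohn's theorem \cite{Kohn}. Let $\mathbf p_k=\sum_i(\Pi_k)_{z_i}$, so that $[\mathbf p_1,\mathbf p_2]=\iu bn_0$ on $\bigwedge^{n_0}\hh$. The groups $\eu^{\iu t\mathbf p_k}$ preserve $D(H_{n_0})$ and commute with the pair interaction. Conjugating $H$ with them and differentiating weakly at $t=0$, we find
\[
(H-E_0)\mathbf p_1\Psi_0=-2\iu b\,\mathbf p_2\Psi_0,\qquad(H-E_0)\mathbf p_2\Psi_0=2\iu b\,\mathbf p_1\Psi_0 .
\]
In particular, $\mathbf p_k\Psi_0\in D(H_{n_0})$ and $\mathbf p_k\Psi_0\perp\Psi_0$. It follows that
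\[
R_0\mathcal J_1\Psi_0=-\iu b^{-1}\mathbf p_2\Psi_0,\qquad R_0\mathcal J_2\Psi_0=\iu b^{-1}\mathbf p_1\Psi_0 .
\]
Since $n_0=NM$, formula \eqref{eq:kubo} becomes
\[
\sigma_{\rm H}=-\frac{2}{b^2L^2}\operatorname{Im}\langle\mathbf p_2\Psi_0,\mathbf p_1\Psi_0\rangle=\frac{n_0}{bL^2}=\frac N{2\pi}.
\]
The same computation applies with $\Pi-a$ in place of $\Pi$, so in this case $\sigma(a)=N/2\pi$ for all real $a$.

(ii) The integers $n_0$ and $\mathcal C$ do not depend on the interaction, so we may take $v=W=0$. Replace $U$ by $tU$ with $t\in[0,1]$. Condition \eqref{eq:gap} holds for all $t$, so both integers are continuous in $t$, and hence constant. At $t=0$ we have $n_0=NM=NbL^2/2\pi$, and $\mathcal C=N$ by the proof of (iii). Theorem~\ref{thm1}(ii) now gives the density of the interacting ground state.
\end{proof}

\end{document}
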